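\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\claim}[1]{\medskip\noindent{\bf Claim #1:}}
\newcommand{\pclaim}[1]{\smallskip\noindent{\bf Proof of Claim #1:}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\def\R{{\mathcal R}}\def\A{{\mathcal A}}\def\J{{\mathcal J}}\def\P{{\mathcal P}}
\def\rk{{\rm rk}}\def\e{\varepsilon}

\begin{document}
\title{Packing Minors Half-Integrally with an Optimal Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Liu proved that the rooted subdivisions of any fixed graph have the half-integral Erd\H{o}s-P\'osa property, and thereby confirmed a conjecture of Thomas on minors. His theorem gives no explicit bound on the size of the covering set.

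We prove that for every graph $H$ and integer $t$, every graph half-integrally packs $k$ rooted subdivisions of $H$, or half-integrally packs $\ell$ $K_t$-minors, or has $O(k+\ell\log\ell)$ vertices meeting all subgraphs of both kinds. It follows that Thomas' conjecture holds with the bound $O(k\log k)$, which is best possible for every $H$ that contains a cycle. It also follows that Liu's theorem holds with a linear bound in every proper minor-closed class.
\end{abstract}

\section{Introduction}

Given a family of subgraphs of a graph, one can ask for many disjoint members, or for few vertices meeting all members. An Erd\H{o}s-P\'osa theorem says that one of the two can always be found. Erd\H{o}s and P\'osa \cite{ep} showed that a graph without $k$ disjoint cycles has $O(k\log k)$ vertices meeting all its cycles. Robertson and Seymour \cite[V]{rs} showed that $H$-minors satisfy such a theorem, with some bound, exactly when $H$ is planar.

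Thomas conjectured that planarity can be dropped if the packed subgraphs may overlap a little. We say that $G$ {\it half-integrally packs} $k$ subgraphs if every vertex of $G$ lies in at most two of them. Liu \cite{liu} proved the conjecture in a stronger form. For a collection $\R=(R_v:v\in V(H))$ of subsets of $V(G)$, call a subdivision of $H$ in $G$ {\it $\R$-compatible} if the branch vertex of each $v$ lies in $R_v$.

\begin{theorem}[\cite{liu}]\label{liu}
For every graph $H$ there is a function $f$ such that for all $G$, $\R$ and $k$, either $G$ half-integrally packs $k$ $\R$-compatible subdivisions of $H$, or at most $f(k)$ vertices meet all of them.
\end{theorem}

The proof in \cite{liu} gives no explicit $f$. For minors, Paul, Protopapas, Thilikos and Wiederrecht \cite{pptw} obtained $f(k)=2^{k^{O_H(1)}}$. The correct order is known when $H$ is planar, even for disjoint packings. It is $k$ for forests, by Fiorini, Joret and Wood \cite{fjw}, and $k\log k$ otherwise, by Cames van Batenburg, Huynh, Joret and Raymond \cite{chjr}.

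Our main theorem is a quantitative form of Theorem \ref{liu}.

\begin{theorem}\label{main}
For every graph $H$ and integer $t$ there is a constant $c$ such that for every graph $G$, every collection $\R=(R_v:v\in V(H))$ of subsets of $V(G)$, and all positive integers $k,\ell$, one of the following holds.
\begin{enumerate}
\item $G$ half-integrally packs $k$ $\R$-compatible subdivisions of $H$.
\item $G$ half-integrally packs $\ell$ subgraphs with a $K_t$-minor.
\item There is $Z\subseteq V(G)$ with $|Z|\le c(k+\ell\log\ell)$ such that $G-Z$ has no $\R$-compatible subdivision of $H$ and no $K_t$-minor.
\end{enumerate}
\end{theorem}

The case $\ell=1$ gives the optimal form of Theorem \ref{liu} in proper minor-closed classes.

\begin{corollary}\label{linear}
For all $H$ and $t$, Theorem \ref{liu} holds with $f(k)=O(k)$ for graphs $G$ with no $K_t$-minor.
\end{corollary}

The case $\ell=k$ gives the optimal form of Thomas' conjecture.

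\begin{corollary}\label{minor}
For every graph $H$ there is a constant $c$ such that for all $G$ and $k\ge2$, either $G$ half-integrally packs $k$ subgraphs with an $H$-minor, or there is $Z\subseteq V(G)$ with $|Z|\le ck\log k$ such that $G-Z$ has no $H$-minor. If $H$ has a cycle, this is best possible up to the value of $c$.
\end{corollary}

\begin{proof}[Proof (assuming Theorem \ref{main})]
Choose $t$ so that $K_t$ has an $H$-minor. There are finitely many graphs, obtained by splitting vertices of $H$, such that having an $H$-minor means containing a subdivision of one of them. Apply Theorem \ref{main} to each, with $\ell=k$ and all $R_v=V(G)$.

The lower bound is the usual one. Take a bounded-degree expander with $n$ vertices and girth $\Omega(\log n)$ \cite{lps}. It half-integrally packs only $O(n/\log n)$ cycles. Its tree-width is $\Omega(n)$, while $H$-minor-free graphs on at most $n$ vertices have tree-width $O(\sqrt n)$ \cite{ast}. So $\Omega(n)$ vertices must be deleted.
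\end{proof}

Together with \cite{fjw}, this determines the order of the half-integral Erd\H{o}s-P\'osa function for the minors of every graph. The same bound holds for unrooted subdivisions of subcubic graphs. We do not prove that Theorem \ref{liu} holds with $f(k)=O(k\log k)$ in full generality. If $H$ has a vertex of degree at least four, or if roots are prescribed, then a $K_t$-minor need not contain the required subdivision, and we do not know how to remove the second outcome of Theorem \ref{main} at this cost.

\subsection{Applications of Theorem \ref{main}}

A proper minor-closed class has finitely many excluded minors \cite[XX]{rs}, so Corollary \ref{minor} gives the following.

\begin{corollary}
Let $\mathcal C$ be a proper minor-closed class. If $\nu$ is the largest number of subgraphs outside $\mathcal C$ that $G$ half-integrally packs, then the least number of vertices whose deletion puts $G$ in $\mathcal C$ lies between $\nu/2$ and $O(\nu\log(\nu+1))$.
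\end{corollary}

The applications in \cite{liu} delete the covering set and then use a theorem on $H$-minor-free graphs, so they now allow $k$ to grow. For instance, for an apex graph $H$, the universal graph constructed there adds $f(k)$ dominating vertices to a graph with $n^{1+o(1)}$ edges. It therefore has $n^{1+o(1)}$ edges whenever $k=n^{o(1)}$.

\section{Proof sketch of Theorem \ref{main} and organization of the paper}

The main case is that $H$ is connected. Let $X$ be a smallest set meeting the subdivisions and the $K_t$-minors, and let $n=|X|$. We look for $\Omega(n)$ subdivisions or $\Omega(n/\log n)$ clique minors. Any set of fewer than $n$ vertices misses one of these objects, so we can afford to delete $\e n$ vertices several times.

\step{Step 1: routers.} After deleting $\e n$ vertices, $G-X$ falls into pieces in which the neighbours of $X$ are well linked. We call them routers (Section \ref{sec:routers}). This is a well-linked decomposition in the sense of Chekuri, Khanna and Shepherd \cite{cks}, but it loses only a constant factor. For the degree measure in minor-free graphs of bounded degree, compare Chang \cite{chang}. Our way of using the excluded minor is modelled on Klein, Plotkin and Rao \cite{kpr}.

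\step{Step 2: small clique minors.} Consider the incidence graph of $X$ and the routers. If it has many $K_t$-minors of logarithmic size, we obtain the second outcome. This is the only source of the logarithm, and the use of small minors follows \cite{fjtw,chjr}. Otherwise it splits into clusters of bounded radius. A rerouting lemma (Section \ref{sec:unavoidable}) then shows that the subdivisions need only boundedly many vertices of $X$.

\step{Step 3: surfaces.} Each router is nearly embedded. The same rerouting lemma turns a subdivision into a linkage problem of bounded complexity on surfaces (Section \ref{sec:near}). As in \cite{liu}, intervals record the use of vortices, and the final paths come from a theorem of Robertson and Seymour. The new point is that such problems can be packed with only a constant loss (Section \ref{sec:surfaces}). For this we combine a duality argument like Alon's for $d$-intervals \cite{alon} with the moats of Goemans and Williamson \cite{gw}.

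\medskip
Section \ref{sec:final} assembles the steps and treats disconnected $H$.

\section{Notations}

Constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ depend only on the fixed parameters of the statement being proved. We write $N(C)$ for the set of vertices outside $C$ with a neighbour in $C$. The {\it congestion} of a family of subgraphs is the largest number of them that contain one vertex.

A {\it template} in $G$ is a graph $H$ with an injection $V(H)\to V(G)$. Its {\it size} is $|V(H)|+|E(H)|$. A {\it realization} is a subdivision of $H$ in $G$ with these branch vertices.

A {\it haven} of order $\theta$ in $G$ assigns to each set $Z$ of fewer than $\theta$ vertices a component $G(Z)$ of $G-Z$, such that $G(Z')\subseteq G(Z)$ when $Z\subseteq Z'$. We put $G(Z)=\emptyset$ when $|Z|\ge\theta$. A haven gives a tangle of order $\lfloor\theta/3\rfloor$ with the same large sides.

A set $Z$ {\it covers} $U$ if $U$ is disjoint from $G(Z)$. The {\it rank} $\rk(U)$ is the least size of a cover, and $U$ is {\it free} if $\rk(U)=|U|$. Below $\theta/3$, this is the rank function of a matroid \cite[X]{rs}. In that range $U$ has a minimum cover $Z$ with $G(Z)$ smallest. We call it the {\it outer cover}; the vertices outside $G(Z)$ form the matroid closure of $U$. By Menger's theorem, a free set $U$ can be linked by $|U|$ disjoint paths to any set of rank at least $|U|$.

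\begin{theorem}[\cite{fjtw}]\label{small}
For every $t$ there is $d$ such that every simple graph with $n$ vertices and average degree at least $d$ has a model of $K_t$ with $O(\log n)$ vertices.
\end{theorem}

\begin{lemma}\label{sparse}
For every $t$ there is $c_t\ge1$ such that every simple $K_t$-minor-free graph $J$ has at most $c_t|V(J)|$ edges, and for every $Z\subseteq V(J)$, the distinct neighbourhoods $N$ of the components of $J-Z$ satisfy $\sum(|N|+1)\le c_t(|Z|+1)$.
\end{lemma}

\begin{proof}
The edge bound follows from Theorem \ref{small}. Assign to as many components as possible a pair of their neighbours, using distinct pairs. The pairs form a graph on $Z$ that is a minor of $J$. It has bounded degeneracy, so it has $O(|Z|+1)$ edges and cliques. The neighbourhood of every unassigned component is a clique. So there are $O(|Z|+1)$ neighbourhoods. Contract one component for each, and apply the edge bound.
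\end{proof}

\section{Unavoidable vertices and small sides}\label{sec:unavoidable}

A {\it linkage} is a union of disjoint paths. It is {\it vital} if it is spanning and no other linkage joins the same pairs of ends.

\begin{theorem}[{\cite[XXI]{rs}; see \cite[Theorem 2]{ak}}]\label{vital}
The path-width of a graph with a vital linkage of $p$ paths is bounded by a function of $p$.
\end{theorem}

We say that $Z$ {\it halves} $U$ in $G$ if every component of $G-Z$ contains at most $|U|/2$ vertices of $U$. Hodor, La, Micek and Rambaud \cite{hlmr} proved that if $G$ has no model of a forest $F$ with all branch sets meeting $U$, then $(G,U)$ has a path-decomposition of width at most $2|V(F)|-2$. A middle bag of it halves $U$. So we have the following.

\begin{theorem}[\cite{hlmr}]\label{tree}
For every $h$ there is $w$ such that for all $G$ and $U\subseteq V(G)$, either at most $w$ vertices halve $U$, or $G$ contains a subdivided complete binary tree of height $h$ with all leaves in $U$.
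\end{theorem}

\begin{lemma}\label{unavoidable}
For every $p$ there is $w$ with the following property. If a template of size at most $p$ has a realization in $G$, and $U$ is contained in all its realizations in $G$, then at most $w$ vertices halve $U$.
\end{lemma}

\begin{proof}
We may delete the branch vertices, since they can be added to the halving set. What remains of a realization is a linkage $L$ of at most $p$ paths, and every linkage with the same pairs of ends contains $U$. By Theorem \ref{tree}, it suffices to bound the height $h$ of a subdivided complete binary tree $T$ with leaves in $U$. Choose $L$, keeping its ends, with as few edges outside $T$ as possible. The leaves of $T$ lie on $L$.

Partition $V(L\cup T)$ as follows. Start with the components of $(V(L),E(L)\cap E(T))$. Add each vertex of $T-V(L)$ to the first of them that it reaches by walking down $T$, always to the left. Each part meets $T$ in a tree with at most three leaves, or not at all.

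Contract the parts in $L\cup T$. The image of $L$ is spanning, and its edges are those of $E(L)-E(T)$. Any other linkage with the same ends would miss one of these edges, and would lift to a linkage contradicting the choice of $L$. So the image is vital. By Theorem \ref{vital}, the contracted copy of $T$ has path-width at most some $w_0(p)$.

A tree of path-width at most $w_0$ can be deleted in $w_0+1$ rounds, where a round deletes one path from each component. The preimage in $T$ of a path can be deleted in three rounds. So $T$ can be deleted in $3(w_0+1)$ rounds. But one round lowers the height of the largest subdivided complete binary tree by at most two. Hence $h\le6(w_0+1)$.
\end{proof}

Deleting vertices can create small sides with many deleted neighbours. The next lemma removes them cheaply.

\begin{lemma}\label{closure}
Let $J$ be $K_t$-minor-free, and let $Q$ be a connected induced subgraph with a haven of order $\theta$. Let $\Lambda\ge2c_t$, and suppose $m:=2c_t|N(Q)|/\Lambda\le\theta/4$. Then there is $Y\subseteq V(Q)$ with $|Y|\le m$ such that for every $W\subseteq V(Q(Y))$ with $|W|<\theta/2$, the set $V(Q(Y))-W-V(Q(Y\cup W))$ has at most $\Lambda|W|$ neighbours outside $Q(Y)$.
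\end{lemma}

\begin{proof}
Start with $Y=\emptyset$. While some $W$ violates the conclusion, contract each component of the displayed set into a neighbour in $W$, and add $W$ to $Y$. This builds a minor of $J$ on $N(Q)\cup Y$, and the step adds more than $\Lambda|W|$ new adjacent pairs. So at all times $\Lambda|Y|\le c_t(|N(Q)|+|Y|)$, which gives $|Y|\le m$.
\end{proof}

\begin{lemma}\label{plus}
Let $Q$ be a connected $K_t$-minor-free graph with a haven of order $\theta$, and let $|Z|\le\theta/5$. There is $Z^+\supseteq Z$ with $|Z^+|\le2|Z|$ such that for every $W\subseteq V(Q(Z^+))$ with $|W|<\theta/5$, the set $U=V(Q(Z^+))-V(Q(Z^+\cup W))$ is covered by $W\cup N(U-W)$, and this cover has size $O(|W|)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{closure} to the subgraph $Q(Z)$ of $Q$ with $\Lambda=2c_t$, and let $Z^+=Z\cup Y$. The set $W'=W\cup N(U-W)$ has the stated size and lies in $Z^+\cup W$. So $Q(W')$ contains $Q(Z^+\cup W)$. As $U-W$ is a union of components of $Q-W'$, it is disjoint from $Q(W')$.
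\end{proof}

\section{Routers}\label{sec:routers}

A connected graph $C$ is {\it $a$-linked} for a set $T$ if, for every $W\subseteq V(C)$, all but at most $a|W|$ of the vertices of $T$ in $C$ lie in one component of $C-W$.

\begin{lemma}\label{expander}
For all $t$ and $\e>0$ there is $a\ge1$ such that for every $K_t$-minor-free graph $G$ and $T\subseteq V(G)$, there are $Z\subseteq V(G)$ and $T'\subseteq T-Z$ with $|Z|+|T-T'|\le\e|T|$ such that every component of $G-Z$ is $a$-linked for $T'$.
\end{lemma}

\begin{proof}
We prove the conclusion for $G[V]$, where $T\subseteq V\subseteq V(G)$, under the following hypothesis and with $a$ depending also on $j$ and $\lambda$. There are disjoint, connected, pairwise adjacent subgraphs $H_1,\dots,H_j$ of $G-V$. Each $x\in T$ lies in a connected subgraph $P_x$ of $G[V]$ adjacent to every $H_i$, and the $P_x$ have congestion at most $\lambda$.

The lemma is the case $j=0$, $\lambda=1$. We use downward induction on $j$. If $j=t-1$, then $T=\emptyset$.

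Let $\Lambda>\lambda$ be an integer with $\Lambda\ge2(\lambda+1)/\e$. We process $V$ piece by piece, sometimes discarding vertices of $T$. Write $\tau(C)$ for the number of undiscarded vertices of $T$ in $C$. For each such $x$ in the unprocessed part, $P_x$ will stay inside that part.

Suppose that a component $D$ of the unprocessed part is not $(3\Lambda+1)$-linked. Below, neighbourhoods are taken in $D$. There is a nonempty $W$ such that the components of $D-W$ fall into two groups, each with $\tau\ge\Lambda|W|$. As $\Lambda>\lambda$, the second group contains some $P_x$ entirely; call it $P$.

Call a nonempty set $C\subseteq V(D)-V(P)$ a {\it candidate} if $D-C$ is connected and $\tau(C)\ge\Lambda|N(C)|$. For $C'\subseteq V(D)-V(P)$, let $\overline{C'}$ be the complement of the component of $D-C'$ containing $P$. Then $C'\subseteq\overline{C'}$ and $N(\overline{C'})\subseteq N(C')$. Applying this to the first group gives a candidate. Let $C$ be a minimal candidate.

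We claim that $\tau(C')\le3\Lambda|N(C')|$ for every $C'\subseteq C$. We have $\overline{C'}\subseteq C$, and if the inclusion is proper, the claim follows from minimality. Otherwise $N(C)\subseteq N(C')$. Removing from $C$ a vertex adjacent to $D-C$ does not leave a candidate, so $\tau(C)\le\Lambda(|N(C)|+1)+1$. The claim follows.

By Menger's theorem with vertex capacities, the undiscarded vertices of $T$ in $C$ can be joined to $N(C)$ by paths of congestion at most $3\Lambda+1$. Put $N(C)$ into $Z$, and discard every $x$ whose $P_x$ meets $N(C)$. This costs at most $(\lambda+1)\tau(C)/\Lambda\le\e\tau(C)/2$.

The graph $H_{j+1}=D-C$ is connected and contains $P$, so it is adjacent to $H_1,\dots,H_j$. For each remaining $x$ in $C$, add to $P_x$ its path to $N(C)$, without the last vertex. Now apply the induction hypothesis to $C$, with $j+1$, $\lambda+3\Lambda+1$ and $\e/2$. Then $C\cup N(C)$ is processed.

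The sets $C$ are disjoint, so the total cost is at most $\e|T|$.
\end{proof}

In a {\it coloured graph} every vertex has at most one colour, and $n(C)$ is the number of colours that appear in $C$. A {\it $\Lambda$-router} is a connected coloured graph $Q$ with a haven of order $\theta_Q$ such that $1\le\theta_Q\le n(Q)$ and, for every $Z$, at most $\Lambda|Z|$ colours appear outside $Q(Z)$. In particular $n(Q)\le\Lambda\theta_Q$. A connected graph with between $1$ and $\Lambda$ colours is a router with $\theta_Q=1$.

\begin{lemma}\label{piece}
For all $t$ and $K\ge1$ there is $\Lambda$ such that every connected $K_t$-minor-free coloured graph $J$ with $n(J)\ge\Lambda$ has a set $P$ with $n(P)\ge K(|N(P)|+1)$ for which one of the following is a $\Lambda$-router: $J[P]$, or $J[P\cup N(P)]$ with the colours on $N(P)$ erased.
\end{lemma}

\begin{proof}
Let $K_0=16c_ttK$. Choose a minimal set $C$ with $n(C)\ge K_0(|N(C)|+1)$. Removing one vertex changes $n(C)$ by at most one, so
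\begin{equation}\label{eq:min}
n(C')\le K_0(|N(C')|+2)+1\quad\text{for all }C'\subseteq C.
\end{equation}
Let $T$ contain one vertex of each colour of $C$. Apply Lemma \ref{expander} to $J[C]$ with $\e=1/K_0$, obtaining $Z,T',a$. Then $|T'|\ge|T|/2$ and $|Z\cup N(C)|+1\le2|T|/K_0$.

Group the components of $J[C]-Z$ by their neighbourhoods in $J$. By Lemma \ref{sparse}, the union $P_0$ of some group has $|T'\cap P_0|\ge4tK(|N(P_0)|+1)$. If $|N(P_0)|<t$, then $n(P_0)$ is bounded by (\ref{eq:min}) and $J[P_0\cup N(P_0)]$ is connected, so take $P=P_0$.

Otherwise the group has fewer than $t$ components, because $J$ has no $K_{t,t}$-minor. One of them, $Q$, has $m:=|T'\cap V(Q)|\ge4K(|N(Q)|+1)$. By (\ref{eq:min}), $n(Q)=O(m)$. If $m<100a$, take $P=V(Q)$.

Otherwise $Q$ has a haven of order $\theta=\lfloor m/4a\rfloor$, which points to the component containing most of $T'\cap V(Q)$. Apply Lemma \ref{closure} with the constant $32ac_t$, and let $P=V(Q(Y))$. Here $|Y|\le|N(Q)|/16a$, so $n(P)\ge m/2$ and $|N(P)|\le2|N(Q)|$. This gives the required inequality.

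Give $J[P]$ the haven $W\mapsto Q(Y\cup W)$ of order $\lfloor\theta/2\rfloor=\Omega(n(P))$. By Lemma \ref{closure} and (\ref{eq:min}), only $O(|W|)$ colours appear in $P$ outside $Q(Y\cup W)$.
\end{proof}

\section{Surfaces}\label{sec:surfaces}

\subsection{Terrains}

A drawing is {\it 2-cell} if all its faces are open discs. A {\it terrain} is a graph $S$ whose components $S_j$ are drawn in disjoint connected closed surfaces $\Sigma_j$ and have havens, of orders $\theta_j$, such that $S_j(Z)$ is 2-cell whenever $|Z|<\theta_j$. Its {\it genus} is the largest Euler genus of a $\Sigma_j$, and its {\it order} is $\min_j\theta_j$. We put $S(Z)=\bigcup_jS_j(Z\cap V(S_j))$. This is again a terrain. Ranks are summed over the components.

For distinct points $x,y\in\Sigma_j$, let $\delta(x,y)$ be the least $|Z|$ such that $x$ and $y$ lie in one face of $S_j(Z)$. The only face of the empty graph is $\Sigma_j$. Points of different surfaces are at infinite distance, and $\delta(x,x)=0$. All distances in this section refer to $\delta$.

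A vertex set is {\it radially connected} if any two members are joined by a sequence of members in which consecutive ones are incident with a common face. A vertex set $U$ {\it separates} two points of $\Sigma_j$ if they lie in different components of the complement of $S[U]$.

\begin{itemize}
\item[(F1)] $\delta$ satisfies the triangle inequality and does not increase when we pass to $S(Z)$. Two vertices on a common face are at distance at most $2$.
\item[(F2)] If $f$ is a face of a nonempty $S_j(Z)$, then the vertices in $f$ are covered by $Z\cap f$ and are radially connected.
\item[(F3)] If $U$ has no vertex within $\delta(x,y)$ of $x$, it does not separate $x$ from $y$. If $\varphi$ is integer-valued and $1$-Lipschitz, then $\{v\in V(S):\varphi(v)\in\{h,h+1\}\}$ separates points with $\varphi\le h-2$ from points with $\varphi\ge h+3$.
\end{itemize}

Fact (F1) holds because faces only grow when vertices are deleted. For (F2), every edge from $S_j(Z)$ into $f$ ends in $Z\cap f$. Two such edges that are consecutive around $f$ lie on a common face of $S$, and every other vertex in $f$ is joined to one of their ends by a path in $f$. For the first part of (F3), the face that witnesses $\delta(x,y)$ misses $S[U]$. For the second, a curve avoiding $S[U]$ gives a sequence of vertices outside $U$ with consecutive ones on a common face, and (F1) applies.

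The tangle of $S_j$ is respectful in the sense of Robertson and Seymour, since a closed curve that meets the drawing only in a small vertex set $Z$ lies in a face of $S_j(Z)$. Let $m$ be the associated metric \cite[XI]{rs}; see also \cite[Section 5]{liu}. If $m(x,y)$ is below the order of the tangle, then $x$ and $y$ lie inside a closed radial walk through at most $m(x,y)$ vertices, so $\delta\le m$.

Conversely, $m\le2$ for vertices on a common face. Also, a vertex on the small side of a separation of order $s$ is within $m$-distance $s$ of the first separator vertex on any path from it \cite[Theorem 5.3]{lt}. So the proof of (F2) gives $m\le4\delta$ on vertices.

\begin{lemma}\label{zone}
Let $x\in V(S_j)$ and $1\le n\le\theta_j/100$. There are disjoint cycles $C_1,\dots,C_n$ bounding increasing discs that contain $x$. Each $C_i$ has rank at least $n$ and distance at least $n$ from $x$. All vertices in the largest disc are within $10n$ of $x$.
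\end{lemma}

\begin{proof}
For $2\le\lambda\le\theta_j/3-5$, by \cite[XIV, (9.2)]{rs}, some cycle bounds an open disc $\Delta_\lambda$ that contains all vertices, edges and faces within $m$-distance $\lambda$ of $x$, and whose closure contains only those within $\lambda+3$. Let $C_i=\partial\Delta_{4n+3i}$. Only the rank needs checking. If $|Z|<n$ and $Z$ covers $C_i$, then $C_i$ and one of its two sides lie in a face of $S_j(Z)$. This face contains $x$ or $\partial\Delta_{20n}$. Both are at $m$-distance more than $4n$ from $C_i$, contrary to $m\le4\delta$.
\end{proof}

By the same comparison of metrics, \cite[XII, (3.2)]{rs} gives the following.

\begin{theorem}\label{linkage}
For all $g,z$ there is $r_0$ with the following property. Let $\Gamma$ be a connected terrain of genus at most $g$ and order at least $r_0$. Take at most $z$ disjoint closed discs that meet $\Gamma$ only in vertices on their boundaries, and whose interiors are pairwise at distance at least $r_0$. Suppose these vertices form a free set of size at most $z$. If a pairing of them is realized by disjoint curves that meet the discs only in their ends, then it is realized by disjoint paths of $\Gamma$.
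\end{theorem}

\subsection{Rings}

The {\it length} of a graph on a set of points is the sum of the distances between adjacent points. We use the following theorem of Agrawal, Klein and Ravi \cite{akr} and Goemans and Williamson \cite{gw}.

\begin{theorem}\label{steiner}
Suppose that a random graph on a finite metric space has length at most $L$ and connects each of some given pairs with probability at least $q$. Then some forest of length at most $2L/q$ connects all these pairs.
\end{theorem}

Indeed, the edge probabilities divided by $q$ are feasible for the cut relaxation of the Steiner forest problem, whose integrality gap is at most $2$. The next lemma is a discrete version of the moat-growing argument in \cite{gw}.

\begin{lemma}\label{rings}
Let $\A$ be a finite set of points of a terrain's surfaces, with positive integers $b(a)$, and let $w\ge10$ be even. There are a forest $F$ on $\A$ of length at most $6w\sum b(a)$ and, for each $a\in\A$, $b(a)$ vertex sets called the rings of $a$, such that the following hold.
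\begin{enumerate}
\item Distinct rings are at distance at least $w-1$, and every ring is at distance at least $w/2$ from $\A$.
\item If $a,a'$ lie on one surface and in different components of $F$, then all rings of $a$, or all rings of $a'$, separate $a$ from $a'$.
\item The rings of $a\in\Sigma_j$ lie within $10w\sum_{a'\in\Sigma_j}b(a')$ of $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Keep a partition of $\A$ into clusters, initially singletons, and radii $\rho_a$, initially zero. Work in rounds. First, while there are $a,a'$ in different clusters with $\delta(a,a')\le\rho_a+\rho_{a'}+4w$, merge these clusters and record the edge $aa'$. Call a cluster $C$ {\it active} if one of its points still needs a ring. For each active $C$, put $\varphi_C(x)=\min_{a\in C}(\delta(a,x)-\rho_a)$, and give such a point the ring
\[\{v\in V(S):\varphi_C(v)\in\{w/2,w/2+1\}\}.\]
Then increase the radii in all active clusters by $w$.

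A new ring is at distance at least $\rho_a+w/2$ from every $a\in\A$. A vertex of an earlier ring is within $\rho_a-w/2+1$ of some $a$. Rings made in the same round are more than $2w$ apart. This gives Statement 1. By (F3), the ring of $C$ separates the points of $C$ from the other points of $\A$ on its surface.

Call $a,a'$ {\it tied} if they are in one cluster in the round in which the first of them gets its last ring. Let $F$ be the union of the paths between tied pairs in the forest of recorded edges. Statement 2 follows.

In any round, contract the clusters in $F$. No inactive cluster is a leaf, because no point in it is tied to a point outside it. So the degrees of the active clusters sum to at most twice their number. An edge $aa'$ has length at most $4w$, plus $w$ for each time that it leaves an active cluster. The total number of active clusters over all rounds is $\sum b(a)$. Hence $F$ has length at most $4w|\A|+2w\sum b(a)$.

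The same count bounds the length of any path of recorded edges, since a path leaves each cluster at most twice. This gives Statement 3.
\end{proof}

\subsection{Skew sets}

A family of vertex sets is {\it skew} if the rank of its union is the sum of the ranks. A set $Z$ {\it damages} $W$ if the rank of $W\cap V(S(Z))$ in $S(Z)$ is less than $\rk(W)$. Deleting $Z$ lowers the rank of a union by at most $|Z|$. So $Z$ damages at most $|Z|$ members of a skew family.

Fix $p$ and $C_1\ge100p$, and assume that $S$ has order at least $C_1$. The {\it guard} of a list of sets of rank at most $p$ is defined in each component $S_j$ as follows. If at least $\theta_j/C_1$ of the sets meet $S_j$, take any $\theta_j$ vertices of $S_j$. Otherwise take the outer cover of their union in $S_j$. The guard of $N$ sets has size $O(N)$.

The list is {\it fresh} if no member is damaged by the guard of its predecessors. At most $2\theta_j/C_1$ members of a fresh list meet $S_j$. A sublist of a fresh list is fresh, since its guards leave more of $S$.

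The next lemma is a linear counterpart of the spider lemma of Marx and Wollan \cite{mw}, versions of which are used in \cite{lt,liu}. We need the bound on important cuts \cite[Chapter 8]{cygan}: for vertices $v,s$ of a graph and an integer $e$, there are at most $4^e$ sets, each avoiding $s$ and with at most $e$ leaving edges, such that every connected set that contains $v$, avoids $s$ and has at most $e$ leaving edges lies in one of them.

\begin{lemma}\label{skew}
There is $\eta=\eta(p)>0$ such that every fresh list $W_1,\dots,W_N$ has a skew sublist with at least $\eta N$ members.
\end{lemma}

\begin{proof}
Let $Z_i$ be the outer cover of $W_1\cup\dots\cup W_i$, and let $A_i$ be the closure of this union. Let $B_i$ be a basis of $W_i\cap V(S(Z_{i-1}))$ in $S(Z_{i-1})$. By freshness, it is a basis of $W_i$, and it lies in $A_i-A_{i-1}$. In each component of $S(Z_N)$ choose a free set as large as the number of vertices of $\bigcup B_i$ in the corresponding $S_j$. Let $D$ be the union of these sets.

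We build a subgraph $F$ from three kinds of paths.
\begin{itemize}
\item Link to $D$ a basis of $A_N$ that includes a basis of each $A_i$. Each vertex of $Z_i$ lies on a different path, which stays outside $A_i$ afterwards.
\item Link $B_i$ to $D$ in $S(Z_{i-1})$, and stop each path at its first vertex in $Z_i$. These paths lie in $A_i-A_{i-1}$. Together with the first linkage, they link $B_i$ to $D$.
\item For each $h\le p$, the $h$-th elements of the sets $B_i$ form a free set, since each is outside the closure of the earlier ones. Link this set to $D$.
\end{itemize}
Add a vertex $s$ adjacent to all of $D$. The other vertices of $F$ have degree at most $\Delta=2p+5$. By the third kind of paths, a set that avoids $s$ and has $e$ leaving edges meets at most $pe$ of the sets $B_i$.

Select each index independently with probability $2\eta$. Call $i$ {\it bad} if, for some $v\in B_i$ and $e\ge1$, one of the $4^e$ sets for $v,s,e$ meets $B_{i'}$ for at least $\max\{1,e/2p\Delta\}$ selected indices $i'\ne i$. This has probability at most
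\[\sum_{e\ge1}p\,4^e2^{pe}(2\eta)^{\max\{1,\,e/2p\Delta\}}\le\tfrac12\]
for small $\eta$, independently of whether $i$ is selected. So for some selection, at least $\eta N$ selected indices are not bad. Let $T$ be the union of their sets $B_i$.

Suppose that a set $Z$ with $|Z|<|T|$ separates $T$ from $D$ in $F-s$. Add to $Z$ the components of $F-s-Z$ that meet $T$. Some component $A$ of the resulting induced subgraph has $z:=|Z\cap A|<|T\cap A|$. It has at most $\Delta z$ leaving edges. It meets more than $z/p$ of the sets $B_i$ in $T$, and at least two of them, because each $B_i$ alone is linked to $D$. So these indices are bad, a contradiction.

Hence $T$ is linked to $D$. The closure of $T$ lies in $A_N$, so its outer cover separates $T$ from $D$. Therefore $T$ is free.
\end{proof}

\subsection{Jobs}

A {\it job} in a terrain $S$ consists of the following.
\begin{itemize}
\item A set $U\subseteq V(S)$ and a set $U_0\subseteq U$ of {\it occupied} vertices that meets every radial component of $U$.
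\item Disjoint pairs of {\it ports}. A port is a vertex outside $U$ with a chosen neighbour in $U_0$. The two ports of a pair may coincide.
\item A {\it label}, which is a finite union of closed intervals of $\mathbb R$.
\end{itemize}
A {\it route} is a linkage in $S-U$ joining the pairs, and we assume that one exists. Its {\it footprint} consists of its vertices and $U_0$.

A {\it class} is a radial component of $U$ together with the ports whose chosen neighbours it contains. Each class has a fixed occupied vertex, its {\it representative}. The job has {\it type} $(c,p)$ if it has at most $c$ classes, at most $p$ pairs and at most $p$ intervals, and the union of its classes has rank at most $p$.

A {\it $k$-packing} is a list of $k$ jobs with pairwise disjoint labels, and footprints for them with congestion at most two. A {\it blocker} of a family of jobs is a pair $(Z,Y)$ with $Z\subseteq V(S)$ and $Y\subseteq\mathbb R$, such that every job has a label meeting $Y$ or has no footprint in $S(Z)$. Its size is $|Z|+|Y|$.

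A job with a footprint in $S(Z)$ induces a job of the same type in $S(Z)$, by restricting $U$. Its classes stay radially connected, since the removed vertices become parts of faces.

\begin{theorem}\label{jobs}
For all $g,c,p$ there is $C$ such that in every terrain of genus at most $g$ and order at least $C$, and for every $k\ge1$, every finite family of jobs of type $(c,p)$ has a $k$-packing or a blocker of size at most $Ck$.
\end{theorem}

\begin{proof}
We use induction on $c$. Whenever we delete a set, we enlarge it, at most doubling its size, so that every component vanishes or keeps half its order. This happens a bounded number of times, so all orders stay above any constant that we need.

Let $r>2p$ be at least the number $r_0$ of Theorem \ref{linkage} for $z=2p+c$. Put
\[\rho_0=10(r+p),\qquad\rho_1=\rho_0+2r+5,\qquad\rho=4\rho_1+2c(p+r),\qquad w=20\rho.\]
A job is {\it crowded} if it has fewer than $c$ classes, or two of its representatives are within $10\rho$.

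\claim{1} The theorem holds for families of crowded jobs.

\pclaim{1} Jobs with fewer classes are covered by induction. Let two representatives of $J$ lie in a face $f$ of $S(Y)$, where $|Y|\le10\rho$. For each route $L$ of $J$, form a new job with the same label. Its set $U'$ consists of $U$, the ports, and the vertices in $f$. Its occupied vertices are $U_0$ and those of $L$ in $U'$. Its pairs are the ends of the components of $L-U'$.

By (F2), and since $L$ enters $f$ only through $Y$, the new job has type $(c-1,3p+30\rho)$. The footprints of the new jobs are exactly those of $J$. So induction applies. $\Box$

\medskip
Now consider uncrowded jobs, together with a finite set $\A$ of points called {\it anchors}. A class is {\it anchored} if its representative is within $\rho$ of an anchor, and then we fix one such anchor for it. Otherwise it is {\it loose}. The {\it potential} of a job is the sum of the ranks of its classes plus the number of loose classes. It is at most $c(p+1)$.

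We prove by induction on $q$ that if $|\A|\le k$, then every family $\J$ of uncrowded jobs of potential at most $q$ has a $k$-packing or a blocker of size $O(k)$. With $\A=\emptyset$ and Claim 1, this proves the theorem.

Say that $(Z,Y)$ {\it harms} $J$ if it blocks $J$, or if the induced job in $S(Z)$, with anchors $\A\cup Z$, is crowded or has smaller potential. Enlarging $Z$ or $Y$ preserves harm. If some pair of size $O(k)$ harms every job, we are done. Indeed, in $S(Z)$ we apply Claim 1 to the crowded jobs and the case $q-1$ to the others, with $k$ replaced by $\max\{k,|\A\cup Z|\}$. So assume that there is no such pair.

For a loose class $K$, Lemma \ref{zone} gives a cycle of rank at least $r+p$ within $\rho_0$ of its representative. Choose $r$ {\it spare} vertices on it that extend a basis of $K$ to a free set, and let $K^+$ be $K$ with these vertices. For an anchored class put $K^+=K$. Let $W(J)$ be the union of the sets $K^+$ of $J$.

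\claim{2} $\rk(W(J))=\sum_K\rk(K^+)$, and if $Z$ damages $W(J)$ then $(Z,\emptyset)$ harms $J$.

\pclaim{2} Suppose that $(Z,\emptyset)$ does not harm $J$; this includes $Z=\emptyset$. Let $Y$ be a minimum cover of $W(J)\cap V(S(Z))$ in $S(Z)$. Then $|Y|\le c(p+r)$. As the induced job is uncrowded, no face of $S(Z\cup Y)$ meets two of the sets $K^+$. Let $Y_K$ be the part of $Y$ in the faces that meet $K^+$.

If $K$ is anchored, then $Y_K$ covers it in $S(Z)$, where its rank is unchanged. If $K$ is loose, it is still loose in $S(Z)$, so these faces contain no vertex of $Z$. Then $Y_K$ covers $K^+$ in $S$ by (F2). In both cases $|Y_K|\ge\rk(K^+)$. Hence $|Y|\ge\sum_K\rk(K^+)\ge\rk(W(J))$. $\Box$

\medskip
Choose a large constant $C_1$ for the guards, then a large multiple $N$ of $k$, and then a large multiple $L$ of $N$. A {\it challenge} consists of a set $Z$ of at most $L$ vertices, a graph $F$ on $\A$ of length at most $L$, and a point $y\in\mathbb R$. Its {\it cost} to $J$ is the sum of four terms:
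\begin{itemize}
\item[(a)] $1$ if $Z$ damages $W(J)$;
\item[(b)] $1$ if the representative of a loose class of $J$ is within $\rho/2$ of $Z$;
\item[(c)] $1$ if $F$ connects the anchors of two classes of $J$;
\item[(d)] $4pN$ if $y$ lies in the label of $J$.
\end{itemize}

\claim{3} There is a probability distribution $\mu$ on $\J$ for which every challenge has expected cost at most $1/100$.

\pclaim{3} Otherwise, by the minimax theorem, there is a random challenge whose expected cost to every job exceeds $1/100$. For each job, one of the four terms has expectation above $1/400$. We harm the four groups of jobs separately, at cost $O(k)$.

For (a), take a maximal fresh list of sets $W(J)$ from the group. A set of size $L$ damages at most $L$ members of a skew family. So skew sublists have at most $400L$ members, and the list has length $O(L)$ by Lemma \ref{skew}. Its guard damages every $W(J)$ in the group. Apply Claim 2.

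For (b), consider the representatives of loose classes that are within $\rho/2$ of $Z$ with probability at least $1/400c$. Take a maximal set of them pairwise more than $\rho$ apart. Each vertex of $Z$ is within $\rho/2$ of at most one of these, so there are $O(L)$. Deleting them makes all the classes considered anchored.

For (c), each job has a pair of anchors that $F$ connects with probability at least $1/400c^2$. By Theorem \ref{steiner}, a forest of length $O(L)$ connects all these pairs. For each of its edges, delete a set witnessing the distance between the ends. The paired anchors now lie in a common face, so the surviving jobs are crowded.

For (d), each label has an interval that contains $y$ with probability $\Omega(1/N)$. Some $O(N)$ quantiles of $y$ meet all these intervals.

So every job is harmed by a pair of size $O(k)$, a contradiction. $\Box$

\medskip
We now obtain a packing from $\mu$.

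\step{Choosing the jobs.} Let $\mu(a)$ be the probability that a job has a class with anchor $a$. Apply Lemma \ref{rings} with
\[b(a)=(r+2c)(\lceil20cN\mu(a)\rceil+1).\]
Since $\sum b(a)=O(N)$, the resulting forest $F$ has length at most $L$. Call $S_j$ {\it overloaded} if $\theta_j<C_1w\sum_{a\in\Sigma_j}b(a)$. At most $L$ vertices suffice to make all overloaded components vanish.

Draw $N$ jobs independently from $\mu$. Mark a job in each of the following cases.
\begin{enumerate}
\item It has a class in an overloaded component.
\item $F$ connects two of its anchors.
\item Its label meets the label of another drawn job.
\item The representative of one of its loose classes is within $\rho/2$ of a representative of another drawn job.
\item Its set $W(J)$ is damaged by the guard of the earlier sets that were not marked for this reason.
\item One of its anchors $a$ is used by at least $20cN\mu(a)$ other drawn jobs.
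\end{enumerate}
Each of the first five events has probability at most $1/100$, by Claim 3 and independence. For the third, note that if two intervals meet, then one contains an end of the other. The sixth has probability at most $1/20$ by Markov's inequality. So for some draw, $N/2$ jobs are unmarked. By Lemma \ref{skew}, we can keep $\Omega(N)$ of them whose sets $W(J)$ are skew. At most $2\theta_j/C_1$ of them meet $S_j$.

Put $\sigma_j=\lfloor\theta_j/(100\cdot20^c)\rfloor$. Applying Lemma \ref{zone} with $n=20^i\sigma_j$ for $1\le i\le c$, we find $c+1$ vertices of $S_j$ that are pairwise more than $2\sigma_j$ apart. Number them from $0$ to $c$ in each component. For one of these numbers, a $1/(c+1)$ fraction of our jobs have no representative within $\sigma_j$ of the vertex $o_j$ with that number. Keep only these jobs. Apply Lemma \ref{zone} at $o_j$ with $n=\lfloor\sigma_j/40\rfloor$. Call its cycles {\it target cycles}, and let $D_j$ be the vertex set of the innermost one.

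At each anchor, divide the jobs that use it into blocks of size $r+1$. At most $rk$ jobs are left over in all. Among the others, choose a maximal set with no two in a common block. It has $\Omega(N)$ members, if $N/k$ is large. For an anchored class of a chosen job, the other $r$ jobs of its block are its {\it donors}.

Give each anchored class of a chosen job $r+2c$ rings of its anchor for its own use. Give each loose class, with representative $x$, the $r$ rings
\[\{v:\delta(x,v)\in\{h,h+1\}\},\qquad h=\rho_0+3,\ \rho_0+5,\ \dots,\ \rho_0+2r+1.\]
Rings of the second kind are pairwise disjoint. For each loose class, at most one ring of the first kind comes within $\rho$ of its representative, and we discard that ring. At least half of the chosen jobs lose at most $2c$ rings. Keep $k$ of them.

All their rings are disjoint. For any two classes of such a job on one surface, the job owns $r$ rings that separate their representatives, by (F3) or Lemma \ref{rings}. If $C_1$ is large, Lemma \ref{rings}(3) shows that all these rings, and the sets $W(J)$, lie outside the target discs.

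\step{Arcs.} Fix $j$ and write $D=D_j$. An {\it arc} is a path that meets $D$ exactly in its ends. Closing it through the innermost disc gives it a class in $H_1(\Sigma_j;\mathbb Z_2)$. We claim that there are a basis of this space and a family of disjoint arcs with $\Omega(\sigma_j)$ members in each class of the basis.

Suppose that we have such arcs for some independent classes that do not span. Take a nonzero linear functional vanishing on them, and represent it by $\mathbb Z_2$-labels on the edges that vanish in the innermost disc. Let $|Z|+1<\lfloor\sigma_j/40\rfloor$. As $S_j(Z)$ is 2-cell, it contains a nonzero cycle. For every vertex $z$, both this cycle and $D$ meet $S_j(Z\cup\{z\})$. So two disjoint paths join the cycle to $D$ in $S_j-Z$, and there is a nonzero arc avoiding $Z$.

By \cite{cggg}, a graph without $m$ disjoint nonzero $D$-paths has $2m-2$ vertices meeting all of them. So there are $m=\Omega(\sigma_j)$ disjoint nonzero arcs, where we take $m$ to be at most a quarter of the size of each old class. As in \cite{hjw}, choose them with as few edges outside the old arcs as possible.

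Then they meet an old arc only if they use one of its ends. Otherwise, follow the old arc from an end to the first new arc. One of the two halves of the new arc combines with this segment into a nonzero arc, contradicting the choice. So at most $2m$ old arcs are lost. A $2^{-g}$ fraction of the new arcs have the same class, which is outside the old span. Repeating this at most $g$ times proves the claim.

\step{Legs.} For each class $K$ of our $k$ jobs and of their donors, take a basis of $K$ and the spare vertices of $K$, if it has any. By skewness and Claim 2, these vertices form a free set. As $C_1$ is large, we can link them to the sets $D_j$ by disjoint paths, called {\it legs}. Choose the legs with as few edges outside the arcs as possible. As above, a leg meets an arc only if some leg ends at an end of that arc. Discard the arcs that meet legs.

For each class $K$ of our $k$ jobs, fix a minimum cover $Y_K$, and call the set of vertices outside $S(Y_K)$ the {\it core} of $K$. By (F2), the core lies in one face of $S(Y_K)$, so it is within $p$ of the representative. The $|Y_K|$ legs from $K$ use all of $Y_K$, one vertex each, and they stay outside the core after that vertex. Hence no other leg and no remaining arc meets the core.

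The cores are pairwise disjoint. Indeed, from a common vertex of the cores of $K$ and $K'$, a path in the core of $K'$ leads to $Y_{K'}$. Its end is outside the core of $K$, so it meets $Y_K$. Thus a leg of $K$ would meet the core of $K'$.

\step{Routing one job.} Take a route of $J$. Keep each of its paths that has fewer than two vertices in $\bigcup Y_K$; such a path lies in a core. From each other path keep the two segments from the ports to the first vertex in $\bigcup Y_K$. Call these first vertices {\it terminals}. It remains to replace the middle parts, which join the terminals in pairs.

In each component that contains a class of $J$, give $J$ the following, for its own use:
\begin{itemize}
\item the parts of the legs that start at its terminals;
\item for each class, the $r$ legs from its spare vertices, or one leg from each donor's class with the same anchor;
\item $r$ target cycles, and $r$ arcs from each class of the homology basis;
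\item the subgraphs induced by its rings.
\end{itemize}
There are enough cycles and arcs because $C_1$ is large. Let $\Gamma$ be the component of the union that contains the target cycles. It meets the cores of $J$ only in terminals.

Every leg and every arc meets every target cycle. So for $|Z|<r$, the target cycles, legs and arcs of $J$ that avoid $Z$ lie in one component $\Gamma(Z)$ of $\Gamma-Z$. Its cycles span $H_1(\Sigma_j;\mathbb Z_2)$, so it is 2-cell. Thus $\Gamma$ is a terrain of order $r$. The terminals are free in $\Gamma$, because they start disjoint legs.

For each class $K$, join the vertices of $K\cap U$ by a tree of curves through faces of $S$. Add the kept segments that lead to terminals, and the edges from their ports to the chosen neighbours. The terminals are leaves of this tree, and it meets $\Gamma$ and the middle parts only in terminals. Thicken it to a disc $\Delta_K$ with the terminals on its boundary.

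Suppose that the representatives $x,x'$ of two classes lie in one face $f$ of $\Gamma(Z)$, where $|Z|<r$. Some ring $R$ of $J$ avoids $Z$ and separates them. Each of the two classes has a spare or donor leg avoiding $Z$. It starts within $\rho_0$ of the representative if the class is loose, and within $3\rho$ otherwise. The ring $R$ has no vertex this close. By (F3), curves avoiding $S[R]$ join $x$ and $x'$ to $\Gamma(Z)$, and hence to the boundary of $f$.

Every component of $S[R]$ lies in $\Gamma(Z)$ or is disjoint from it. So the part of $S[R]$ in the open disc $f$ is compact, and the two curves can be joined near the boundary of $f$. This contradicts the choice of $R$. Hence the discs $\Delta_K$ are at distance at least $r$ in $\Gamma$.

Theorem \ref{linkage} now replaces the middle parts by disjoint paths in $\Gamma$. This gives a route of $J$ whose footprint lies in its cores and its graphs $\Gamma$.

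The cores, legs and arcs given to different jobs are disjoint. So are the rings and target cycles given to different jobs. Hence the $k$ footprints have congestion at most two, and the labels are disjoint by construction.
\end{proof}

\section{Using near embeddings}\label{sec:near}

We use the structure theorem of Robertson and Seymour \cite[XVI]{rs} in the following form.

\begin{theorem}\label{structure}
For every $t$ there is $\xi$ such that every $K_t$-minor-free graph $Q$ with a haven of order $\theta\ge\xi$ has a set $A$ of at most $\xi$ vertices with the following properties. The graph $Q-A$ is an edge-disjoint union of subgraphs, called flaps and vortices. Each has a set of attachments, and two of them share only common attachments.
\begin{enumerate}
\item A flap has at most three attachments. Any two are joined by a path in the flap that avoids the third.
\item The skeleton, obtained by joining every two attachments of each flap, has a 2-cell drawing in a surface of Euler genus at most $\xi$. In it, each flap with three attachments bounds a face.
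\item There are at most $\xi$ vortices. The attachments $v_1,\dots,v_m$ of a vortex form, in this order, a cycle of the skeleton that bounds a face. The vortex has a path-decomposition $(B_1,\dots,B_m)$ with $v_i\in B_i$ and $|B_i\cap B_{i+1}|\le\xi$.
\item If $A\subseteq Z$ and $|Z|<\theta/\xi$, then $Q(Z)$ contains an attachment.
\end{enumerate}
\end{theorem}

\begin{proof}
Dvo\v{r}\'ak's version \cite[Theorem 7]{dvorak}, restated in \cite[Section 10]{liu}, gives Statements 1 and 2, with a bounded number of vortices of bounded depth drawn in faces of the skeleton. It also gives a respectful tangle in the skeleton that is conformal with our tangle, and whose order exceeds any prescribed function of the depth.

Take the block of the skeleton to which this tangle points. It is 2-cell and has representativity at least two, so its faces are bounded by cycles \cite[Section 5.5]{mt}. If such a face contains a vortex, merge everything drawn inside it into one vortex attached to the whole cycle.

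The other blocks hang at single vertices. So any two vertices of the cycle are joined by a curve in the face that meets the skeleton only at its ends and crosses each old vortex at most once. Hence the new vortex has bounded depth, and \cite[IX, (8.1)]{rs} gives the path-decomposition.

If Statement 4 failed, $Q(Z)$ would lie inside a flap or a vortex. In the second case, the haven chooses a side of each set $B_i\cap B_{i+1}$, and so points into a single bag. Either way, a bounded set would separate the haven from the large block of the skeleton, contrary to conformality.
\end{proof}

Fix such a structure, with $\theta$ large. We call the index $i$ of a bag, in a specified vortex, a {\it position}. The {\it scaffold} $S$ consists of the attachments and, for each flap with an attachment, a new {\it centre} adjacent to its attachments. It is connected and is drawn in the same surface.

A subgraph of $S$ {\it lifts} to $Q$: replace each centre by paths in its flap that join its neighbours in the subgraph and avoid the other attachments. Disjoint subgraphs have disjoint lifts.

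For $Z\subseteq V(S)$, let $Z_0$ be the set of attachments that are in $Z$ or adjacent to a centre in $Z$. Let $Z'$ consist of $A$, $Z_0$, and the sets $B_i\cap(B_{i-1}\cup B_{i+1})$ with $v_i\in Z_0$. Then $|Z'|=O(|Z|+1)$.

If $|Z'|<\theta/\xi$, then $Q(Z')$ contains an attachment, and it meets no bag $B_i$ with $v_i\in Z_0$. So a path of $Q(Z')$ through a vortex can be followed in $S-Z$ along the cycle of that vortex. Hence the attachments in $Q(Z')$ lie in one component $S(Z)$ of $S-Z$. This defines a haven of order $\Omega(\theta)$ in $S$. Moreover:
\begin{itemize}
\item[(S1)] $Q(Z')$ meets a bag $B_i$ only if $v_i\in S(Z)$. It has an edge or a non-attachment vertex in a flap only if the centre is in $S(Z)$.
\end{itemize}

Let $\e>0$ be small, and put $\sigma=\lfloor\e\theta/(\xi+1)\rfloor$. As long as the deletion of fewer than $\sigma$ further vertices leaves a large component that is not 2-cell, delete them and redraw that component in a surface of smaller Euler genus. This happens at most $\xi$ times. So:
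\begin{itemize}
\item[(S2)] There is $Z_*$ with $|Z_*|+\sigma\le\e\theta$ such that $S_*=S(Z_*)$, with its haven truncated to order $\sigma$, is a terrain of genus at most $\xi$.
\end{itemize}

\begin{lemma}\label{crossbar}
For all $t,\Lambda$ and $\e>0$ there is $b$ such that every $K_t$-minor-free $\Lambda$-router $Q$ has disjoint sets of colours, called groups, with the following properties. Each group has size at most $b$, and all but $\e n(Q)$ colours are in groups. For every partition of the groups into bundles, there are connected subgraphs of $Q$ with congestion at most two, one for each bundle and containing all its colours.
\end{lemma}

\begin{proof}
If $\theta=\theta_Q$ is bounded, use one group. Otherwise (S2) and Lemma \ref{zone} give nested cycles $C_0,\dots,C_{m+1}$ in $S_*$, of rank at least $m=\Omega(\theta)$. Hence there are $m$ disjoint paths from $C_0$ to $C_{m+1}$. Call the lifts of these paths {\it rows}, and the lifts of $C_1,\dots,C_m$ {\it columns}. Every row meets every column, since two paths through a centre share an attachment.

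Let $Z\subseteq V(Q)$ with $|Z|<m$. We claim that all rows and columns avoiding $Z$ lie in $Q(Z)$. Let $Y$ consist of the attachments in $Z$ and the centres of the flaps with a non-attachment vertex in $Z$. Some $C_i$ with $1\le i\le m$ avoids $Y$, and by its rank it lies in $S(Z_*\cup Y)$. The lift of $S(Z_*\cup Y)$ is connected and avoids $Z$. It contains an attachment of $Q(Z\cup(Z_*\cup Y)')\subseteq Q(Z)$. So one column lies in $Q(Z)$, and the claim follows.

Let $T$ contain one vertex of each colour. By the claim and the definition of a router, a set $Z$ separates only $O(|Z|)$ vertices of $T$ from the columns. So $T$ can be joined to the columns by paths of bounded congestion, each ending at its first column. Divide the columns into $\lceil2/\e\rceil$ nearly equal bands of consecutive columns. Some band, with $m'=\Omega(\theta)$ columns, receives at most $\e|T|/2$ of the paths.

Take the other paths, the other columns, and lifts of paths that join consecutive columns outside the band through the annulus between them. Their union has bounded degree, has at most two components, and avoids the columns of the band. For any constant $b_1$, it contains disjoint trees, each with between $b_1$ and $O(b_1)$ vertices of $T$, that miss fewer than $2b_1$ of its vertices in $T$. Choose $b_1>\Lambda$ with $|T|/b_1\le m'/2$. The colours of $T$ in these trees are the groups.

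Choose $m'$ rows, and on each a vertex in a different column of the band. Let $D$ be the set of these vertices. It meets $Q(Z)$ whenever $|Z|<m'$. Also, a set of fewer than $i$ vertices cannot cover $i$ of the trees, because $b_1>\Lambda$. By Menger's theorem there are disjoint paths to $D$, one from each tree. Choose them with as few edges outside the rows as possible.

If no path ends on a chosen row, then no path meets it, for otherwise we could reroute along the row. So at least $m'/2$ rows are untouched. Give each bundle its trees, their paths, the columns at the ends of these paths, and one untouched row. The trees and these columns are disjoint. The paths and these rows are disjoint. So the congestion is at most two.
\end{proof}

We regard the positions of each vortex as consecutive integers on the real line, so that a set of positions is described by a label.

\begin{lemma}\label{tame}
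For all $t,p$ there is $p'$ such that the following holds when $\e$ is small and $\theta$ is large. Let $Z\subseteq V(S)$ consist of $Z_*$ and fewer than $\sigma$ further vertices. There is $Z^\circ\subseteq V(Q)$ of size $O(|Z|+1)$ such that, for every template of size at most $p$ with a realization in $Q(Z^\circ)$, there is a job of type $(p',p')$ in $S_*$ with these properties.
\begin{enumerate}
\item It has a footprint in $S(Z)$, and its label contains no position $i$ with $v_i\in Z$.
\item For every footprint, the template has a realization in $Q$ that uses only attachments in the footprint, non-attachment vertices of flaps whose centres are in the footprint, and non-attachment vertices of bags whose positions are in the label.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{plus} in $S$, and put $Z^\circ=(Z^+)'$. Let $M$ be a realization in $Q(Z^\circ)$.

Call a flap {\it special} if one of its non-attachment vertices is a branch vertex, or it contains an edge of $M$ at a branch vertex. There are $O(1)$ special flaps. Remove their edges and non-attachment vertices from $M$, and add their centres as isolated vertices. In any other flap, the edges of $M$ form at most one path between two attachments. Replace this path by the path through the centre.

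The result $\widehat M$ realizes a template of bounded size in the union of $S$ and the vortices. Its branch vertices are the remaining old ones, the special centres, and the attachments at which $M$ enters special flaps. Every realization of the new template lifts to one of the old. By (S1), $\widehat M\cap S\subseteq S(Z^+)$.

Among the realizations in $\widehat M\cup S(Z^+)$, choose $\widehat M$ with the fewest vortex edges. Let $T$ be the set of vertices of $S$ incident with these edges. Every realization in $\widehat M\cup S(Z^+)$ contains $T$. Let $w$ be given by Lemma \ref{unavoidable}. A free set of $2w+1$ vertices in $S(Z^+)$ cannot be halved by $w$ vertices. So $T$ has rank at most $2w$ in $S(Z^+)$.

Hence a bounded set $W$ covers, in $S(Z^+)$, both $T$ and the branch vertices that lie in $S$. Put $U_1=V(S(Z^+))-V(S(Z^+\cup W))$. Every component of $S[U_1]$ meets $W$. By Lemma \ref{plus}, the set $W'=W\cup N(U_1-W)$ is bounded and covers $U_1$.

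Define a job as follows. Its occupied vertices are those of $\widehat M$ in $U_1$. Its set $U$ is the union of the radial components of $U_1$ that contain an occupied vertex. Its pairs are the ends of the components of $(\widehat M\cap S)-U_1$. These components are paths whose ends have neighbours of $\widehat M$ in $W$, so there are boundedly many.

The label consists of the positions $i$ such that $v_i\in U_1$, or $B_i$ contains an end of a vortex edge of $\widehat M$, or $B_i$ contains a vertex of $\widehat M-V(S)$. By (S1), $v_i\in S(Z^+)$ for all these positions. If exactly one of $v_i,v_{i+1}$ is in $U_1$, then one of them, or the centre between them, is in $W'$. So the positions with $v_i\in U_1$ form boundedly many intervals.

Each component of the part of $\widehat M$ in a vortex meets an interval of bags, and contains a vertex of $T$ or a branch vertex. So the whole label is a union of boundedly many intervals. Any route of the job completes the rest of $\widehat M$ to a realization, whose lift satisfies Statement 2.
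\end{proof}

\section{Half-integral Erd\H{o}s-P\'osa property}\label{sec:final}

\begin{lemma}\label{key}
For all $p$ and $t\ge4$ there is $\gamma>0$ with the following property. Let $\P$ be a set of connected templates of size at most $p$ in $G$. Let $X$ be a smallest set meeting all their realizations, with $n=|X|\ge2$, and suppose that $G-X$ has no $K_t$-minor. Then $G$ half-integrally packs $\lfloor\gamma n\rfloor$ realizations, or $\lfloor\gamma n/\log n\rfloor$ subgraphs with a $K_t$-minor.
\end{lemma}

\begin{proof}
We may assume that $n$ is large. Subdivide twice every edge incident with $X$. This changes neither the hypotheses nor the conclusions. Now $X$ is independent, and every other vertex has at most one neighbour in $X$, which we regard as its colour. Put $\e=1/20$. Take $d$ from Theorem \ref{small}, and $\Lambda$ from Lemma \ref{piece} with $K=d/\e$.

\step{Step 1: routers.} Start with the graph $G-X$, and with all colours active. While some component has at least $\Lambda$ active colours, apply Lemma \ref{piece} to it, using the active colours only. Record the router, remove $P\cup N(P)$, and put $N(P)$ into a set $Z_0$. A colour is {\it retired}, and stops being active, once it has appeared in $d$ recorded routers.

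The sets $P$ satisfy $\sum n(P)\le dn$. So $|Z_0|\le\e n$, and there are at most $\e n$ recorded routers. The components left at the end that have an active colour are routers with $\theta_Q=1$. Call them {\it leftovers}.

Let $B$ be the bipartite graph that joins each router to its colours. Let $G_1$ consist of $X$, the routers, and the edges from each coloured vertex of a router to its colour. Every realization is connected and meets $X$. So one that avoids $Z_0$ and the retired vertices lies in $G_1$.

\step{Step 2: clique minors.} Apply Lemma \ref{crossbar} to the recorded routers, with $\e/d$. Give each leftover a single group. Let $X_1$ initially consist of the colours that some router leaves outside its groups, so that $|X_1|\le\e n$.

Call a model of $K_t$ {\it short} if it has at most $C\log n$ vertices, where $C$ is a constant chosen below. While $B-X_1$ has a short model, take one that uses $O(\log n)$ edges. For each of its edges $xQ$, add to $X_1$ the group of $x$ in $Q$.

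The chosen models use different vertices of $X$ and different groups. By Lemma \ref{crossbar}, they give subgraphs of $G$ with $K_t$-minors and congestion at most two. Each model adds $O(\log n)$ vertices to $X_1$. So either we obtain $\Omega(n/\log n)$ of them and are done, or the process ends with $|X_1|\le2\e n$.

Assume the latter. Given a constant $R$, we can choose $C$ so that Theorem \ref{small} gives:
\begin{itemize}
\item[$(\dagger)$] Every simple graph on at most $Rn$ vertices that is a minor of $B-X_1$, with branch sets of radius at most $R$, has average degree less than $d$.
\end{itemize}
The value of $R$ needed below will not depend on $C$.

\step{Step 3: bounded degrees.} At most $\e n$ retired vertices lie outside $X_1$. Otherwise they and the recorded routers span a subgraph of $B-X_1$ with average degree at least $d$. Delete $X_1$ and the retired vertices.

Merge leftovers that now have the same nonempty set of colours into one {\it node}, with $\theta_Q=1$. For such a node, $Q(\emptyset)$ means all of it. Each recorded router is also a node. The proof of Lemma \ref{sparse}, with $(\dagger)$ in place of the excluded minor, shows that there are $O(n)$ nodes. So the incidence graph $B'$ of nodes and remaining colours has $O(n)$ edges.

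Delete also the at most $\e n$ vertices of $X$ whose degree in $B'$ exceeds a suitable constant $d'$. So far, including $Z_0$, we have deleted at most $5\e n$ vertices.

\claim{1} Every subgraph of $B'$ can be partitioned into connected clusters of radius at most a constant $R_0$, with at most $\e n$ edges between clusters.

\pclaim{1} We contract stars, as in \cite{chw}. Start with singletons. By $(\dagger)$, the simple graph of adjacent clusters is $d$-degenerate, so its edges are covered by $2d$ star forests. One of these accounts for a $1/2d$ fraction of the edges between clusters. Contract it. After a bounded number of rounds, at most $\e n$ edges remain between clusters. Each round takes the radius from $\rho$ to at most $3\rho+1$. This determines $R_0$ and $R$. $\Box$

\step{Step 4: few vertices of $X$.}

\claim{2} There are constants $s$ and $\e_1>0$ with the following property. Let $Y\subseteq X$, and let $Z_Q\subseteq V(Q)$ for each node $Q$, with $|Y|+\sum|Z_Q|\le\e_1n$. Then some realization $M$ in $G_1$ avoids $Y$ and the deleted vertices of $X$, has at most $s$ vertices in $X$, and satisfies $M\cap Q\subseteq Q(Z_Q)$ for every node $Q$.

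\pclaim{2} If $Z_Q=\emptyset$, put $Q^\circ=Q$. If $|Z_Q|>\theta_Q/5$, put $Q^\circ=\emptyset$. Otherwise put $Q^\circ=Q(Z_Q^+)$, using Lemma \ref{plus}. Delete $Y$, the sets $Z_Q^+$, and all colours that appear in some $Q-Q^\circ$. For small $\e_1$ these are at most $\e n$ vertices.

Let $w$ be given by Lemma \ref{unavoidable} for $p$. By Lemma \ref{plus} and the definition of a router, the following holds; it is trivial when $\theta_Q$ is bounded.
\begin{itemize}
\item[$(*)$] If $|W|\le w$, all but $O(1)$ remaining colours of $Q^\circ$ appear in one component of $Q^\circ-W$. If $W=\emptyset$, all of them do.
\end{itemize}

Apply Claim 1 to what remains of $B'$. The deleted vertices, together with the ends in $X$ of the edges between clusters, number fewer than $n$. So some realization avoids them all. It lies in the subgraph $G_2$ of $G_1$ induced by the vertices of $X$ and the graphs $Q^\circ$ of one cluster. Among the realizations of its template in $G_2$, choose $M$ with the fewest vertices in $X$.

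First, each $Q^\circ$ has at most $s_1=O(1)$ neighbours in $V(M)\cap X$. Indeed, these neighbours lie in every realization in $G_2-(X-V(M))$. So $w$ vertices halve them, by Lemma \ref{unavoidable}, and $(*)$ bounds their number.

Let $m>d'$ be a large constant, and suppose that $|V(M)\cap X|$ is much larger still. Then one subdivided edge of $M$ contains many disjoint subpaths, called {\it stretches}, each with many vertices of $X$ and each starting at a vertex of $X$, its {\it mark}. The cluster has a spanning tree of depth at most $R_0$. So some vertex of the cluster is joined to $m$ marks by paths of length at most $R_0$ that are otherwise disjoint. As $m>d'$, this vertex is a node $Q$.

Let $F$ be the subgraph of $G_2$ induced by the vertices of $X$ and the graphs $Q_1^\circ$ of the nodes $Q_1$ on these paths. It has at most $mR_0$ vertices in $X$. At most $(mR_0+1)(s_1+1)$ vertices of $V(M)\cap X$ lie in $F$ or have a neighbour in $F$. So each of the $m$ stretches has a subpath that avoids $F$ and contains more than $mR_0$ vertices of $X$. Choose a vertex $u_i$ on the $i$-th of these subpaths.

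The vertices of this subpath have degree two in $M\cup F$. A realization in $M\cup F$ that avoids $u_i$ therefore avoids the whole subpath, and has fewer vertices in $X$ than $M$. So every realization in $M\cup F$ contains $u_1,\dots,u_m$, and some set $W$ of at most $w$ vertices halves them.

On the other hand, join $u_i$ along its stretch to the mark, and then through the $i$-th path of nodes to a colour of $Q^\circ$. This gives $m$ connected subgraphs of $M\cup F$, with congestion at most two, that reach different colours of $Q^\circ$. By $(*)$, all but $O(1)$ of the $u_i$ lie in one component of $(M\cup F)-W$. This is a contradiction for large $m$. $\Box$

\step{Step 5: packing.} Call a node {\it large} if $\theta_Q\ge\theta_1$, and {\it small} otherwise, where $\theta_1$ is a large constant. For each large node, fix a structure as in Section \ref{sec:near}, using a small constant $\e_2$ in (S2). Let $S$ be the disjoint union of the terrains $S_*$. Place on the real line, as distinct integers, the vertices of $X$, the small nodes, and the positions of all vortices, keeping those of each vortex consecutive.

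A realization $M$ from Claim 2 meets at most $sd'$ nodes. Its intersection with a node realizes a template of bounded size, whose branch vertices are those of $M$ and the ends of its edges to $X$. So the jobs supplied by Lemma \ref{tame} for its large nodes combine into one job in $S$. Add to its label the vertices of $X$ and the small nodes that $M$ meets. The type of this job is bounded independently of $\theta_1$ and $\e_2$. Let $\J$ be the family of all jobs that arise in this way.

We show that $\J$ has no blocker $(Z,Y)$ of size at most $\e_3n$, for a small constant $\e_3$. For each position $i\in Y$, add $v_i$ to $Z$. Define the sets $Z_Q$ as follows.
\begin{itemize}
\item For a small node in $Y$, or a large node whose terrain contains at least $\sigma$ vertices of $Z$, take any $\theta_Q$ vertices.
\item For any other large node, take the set $Z^\circ$ of Lemma \ref{tame}, applied to $Z_*$ together with the part of $Z$ in its scaffold.
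\item For any other small node, take $Z_Q=\emptyset$.
\end{itemize}
(If adding the $v_i$ brings the part of $Z$ in a scaffold to $\sigma$ vertices, use the first rule.) The large nodes satisfy $\sum\theta_Q\le dn$. Choose $\e_2$ small, then $\theta_1$ large, and then $\e_3$ small. Then $|Y\cap X|+\sum|Z_Q|\le\e_1n$, and the order of $S$ is large enough for Theorem \ref{jobs}. Claim 2 and Lemma \ref{tame} give a job of $\J$ that $(Z,Y)$ does not block.

By Theorem \ref{jobs}, $\J$ has a packing of $\Omega(n)$ jobs. By Lemma \ref{tame}(2), each footprint gives a realization of a template in $\P$. An attachment, or a non-attachment vertex of a flap, lies in at most two of these realizations, by the bound on the footprints. Every other vertex lies in at most one, because the labels are disjoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $t\ge4$ and that the first two outcomes fail.

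Suppose first that $H$ is connected. Let $\P$ consist of the $\R$-compatible templates of $H$ and all templates of the finitely many graphs obtained by splitting vertices of $K_t$, as in Corollary \ref{minor}. Let $X$ be a smallest set meeting their realizations, and put $n=|X|$. Then $G-X$ has no $K_t$-minor. If $n\ge2$, Lemma \ref{key} gives $\lfloor\gamma n\rfloor<k+\ell$ or $\lfloor\gamma n/\log n\rfloor<\ell$. Hence $n=O(k+\ell\log\ell)$.

In general, the connected case, applied to $K_1$ with an empty root set, lets us delete $O(1+\ell\log\ell)$ vertices so that no $K_t$-minor remains. It remains to find a covering set of size $O(k)$ when $G$ has no $K_t$-minor. We use induction on the number $h$ of components $H_1,\dots,H_h$ of $H$. All subdivisions below are compatible with the given roots.

We begin as in \cite{liu}. Consider the graphs obtained from $H$ by joining two components by a new edge, each end of which is an old vertex or a new unrooted vertex subdividing an edge. Their subdivisions contain subdivisions of $H$. By induction, we can delete $O(k)$ vertices meeting all of them. After this, no component of $G$ contains two components of a subdivision of $H$, since a shortest path between two such components would give one of the new graphs.

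For a component $C$ of $G$, let $a(i,C)$ be the largest number of subdivisions of $H_i$ that $C$ half-integrally packs. Call $C$ {\it large for $i$} if $a(i,C)\ge k$, and {\it small for $i$} otherwise. Call $i$ {\it rich} if the numbers $a(i,C)$ over the components small for $i$ sum to at least $10h^2k$.

For each $i$ that is not rich, and each $C$ that is small for $i$, delete $O(a(i,C))$ vertices meeting all subdivisions of $H_i$ in $C$. This costs $O(k)$ in total. We claim that no subdivision of $H$ remains.

Suppose that one does. It places the graphs $H_i$ with $i$ not rich in distinct components that are large for them. Reserve these components for those indices. Assign each other component to an index in $\{1,\dots,h\}$, uniformly and independently.

For a rich $i$, the sum of $a(i,C)$ over the small components assigned to $i$ has mean at least $9hk$, and its variance is at most $k$ times its mean. By Chebyshev's inequality, it is less than $k$ with probability less than $1/h$. So there is an assignment in which, for every $i$, the components given to $i$ half-integrally pack $k$ subdivisions of $H_i$. Different indices use different components. Hence $G$ half-integrally packs $k$ $\R$-compatible subdivisions of $H$, a contradiction.
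\end{proof}

\end{document}
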